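# The sharp threshold for global regularity of vortex patches and periodic vortex layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Euler vortex patches with $C^{1,\epsilon}$ boundary are globally regular, in the plane and in the horizontally periodic setting. We determine how far the Hölder hypothesis can be weakened. Under a mild monotonicity assumption on the modulus $\varphi$, all $C^{1,\varphi}$ patches stay $C^1$ for all time if and only if
$$\int_0\frac{|\log\varphi(r)|}{r|\log r|^2}\,dr=\infty .$$
Whenever the integral converges, we construct a $C^{1,\varphi}$ patch, or periodic layer, with Lipschitz velocity that forms a right-angle corner in finite time. We also prove short-time persistence under the Dini condition alone.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$, and let $U$ be the plane or the cylinder $\Pi=\mathbb C/\mathbb Z$. Objects on $\Pi$ are identified with their periodic lifts. The Euler equations are
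$$
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K_U*\omega,\qquad K_{\mathbb C}=K=\frac{i}{2\pi\bar z},\quad K_\Pi=\frac i2\cot\pi\bar z. \tag{1.1}
$$
Bounded, compactly supported vorticity has a unique global weak evolution and is transported by the flow ([Y]; for $\Pi$ see [AHK, §§5–7]).

A *domain* is a bounded open subset of $U$ whose boundary is a finite union of disjoint Jordan curves. On $\Pi$ this includes vortex layers. If $\omega(0)=1_{\Omega_0}$, then $\omega(t)=1_{\Omega_t}$, and we write $\Gamma_t=\partial\Omega_t$.

A *modulus* is a nondecreasing $\varphi:(0,1]\to(0,1]$ with $\varphi(0+)=0$. A boundary is $C^{1,\varphi}$ if it is $C^1$ and its tangent lines at $x,y$ make an angle $O(\varphi(|x-y|))$. For a positive function $w$ put $w_*(r)=\int_0^r w(s)\,ds/s$, and call $w$ *Dini* if this is finite.

### Previous results

* Global persistence of $C^{1,\epsilon}$ regularity in the plane is due to Chemin [Ch], Bertozzi–Constantin [BC] and Serfati [S1]. Ambrose, Hadadifard and Kelliher [AHK, Theorem 10.1] proved it for periodic patches and layers.
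* Below the Hölder scale, the best result I know is Lee's local theorem in the plane [L]. In its model case, a $C^{1,|\log r|^{-s}}$ boundary with $s>3$ remains $C^{1,|\log r|^{1-s}}$ for a short time. Lee leaves global regularity and finite-time singularity formation open.
* Kiselev and Luo [KL] showed that $C^2$ regularity can be lost. Those patches remain $C^{1,\epsilon}$.
* For initially singular patches, regularity persists away from the singular set [Da], and acute corners become cusps [EJo] (see also [EJe]). There are rotating patches with permanent right angles [HTZ]. Numerics indicate that obtuse corners flatten [CD, CS].

### New results

Call a modulus *regular* if, for some $s>1>\alpha>0$, the function $\varphi(r)|\log r|^s$ is nondecreasing near $0$ and $\varphi(r)r^{-\alpha}$ is nonincreasing near $0$. Put
$$J(\varphi)=\int_0^{1/2}\frac{|\log\varphi(r)|}{r|\log r|^2}\,dr .$$

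**Theorem 1.** *Let $U$ be the plane or the cylinder, and let $\varphi$ be a modulus.*

**(a)** *Suppose that $\varphi$ is regular and $J(\varphi)=\infty$. If $\Omega_0$ is a domain with $C^{1,\varphi}$ boundary, then for all $t$ the boundary $\Gamma_t$ is $C^{1,\varphi_*}$ and $u(t)$ is Lipschitz.*

**(b)** *Suppose that $J(\varphi)<\infty$. There are a domain $\Omega_0$ and a time $0<T_*<\infty$ such that:*

* *for $0\le t<T_*$, the boundary $\Gamma_t$ is $C^{1,\varphi}$ and $u(t)$ is Lipschitz;*
* *$\|\nabla u(t)\|_\infty\to\infty$ as $t\uparrow T_*$;*
* *$\Gamma_{T_*}$ is $C^1$ except at one point, where two arcs meet with perpendicular tangent half-lines.*

*The domain can be taken simply connected or, on $\Pi$, a layer.*

For $\varphi=r^\epsilon$ we have $\varphi_*=\varphi/\epsilon$, so (a) contains the $C^{1,\epsilon}$ theorems above. For
$$\varphi(r)=\exp\Big(-\frac{|\log r|}{(\log|\log r|)^{p}}\Big)\qquad(r\text{ small},\ p>0),$$
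global regularity holds exactly when $p\le1$. Corners form from $C^{1,|\log r|^{-s}}$ data for every $s$, so Lee's theorem cannot be made global. To my knowledge, (b) is the first proof that an Euler patch with $C^1$ boundary can cease to be $C^1$. Whether this can happen instantaneously is not addressed here.

Part (a) follows from an estimate that loses no regularity and needs neither decay nor periodicity. A *patch solution* is a bounded, continuous, divergence-free field $u(t,z)$ on the plane with $\operatorname{curl}u=1_{\Omega_t}$, where the open sets $\Omega_t$ are transported by $u$. This includes the patches above and unbounded patches in Serfati's class [S2].

With $y\wedge z=\operatorname{Im}(\bar yz)$, define the following variant of Jones's numbers [J], for $x\in\Gamma$:
$$
\beta_x(r)=\sup\Big\{\frac{|y\wedge z|}{r^2}:\ x+y,\ x+z\in\Gamma,\ |y|^2+|z|^2\le r^2\Big\},\qquad \beta(\Gamma,r)=\sup_{x\in\Gamma}\beta_x(r).
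$$
A *gauge* of exponent $\alpha\in(0,1)$ is a function $w>0$ on $(0,1]$ with $w(1)\ge1$ and $w(r)\le\max(r/s,s/r)^\alpha w(s)$ for all $r,s$. We set $w(r)=w(1)$ for $r>1$.

**Theorem 2.** *Consider a patch solution with $|u|\le M$. Suppose $\beta(\Gamma_0,\cdot)\le w$ for a Dini gauge $w$ of exponent $\alpha$. Let*
$$S(V)=1+\int_0^1\min\{1,e^Vw(r)\}\frac{dr}r,\qquad V'=C_0S(V),\quad V(0)=0,$$
*where $C_0=C_0(M,\alpha)$. As long as $V(t)$ is finite,*
$$\beta(\Gamma_t,\cdot)\le e^{2+V(t)}w,\qquad \|\nabla u(t)\|_\infty\le C_0S(V(t)).$$

**Corollary 3.** *Let $\Omega_0$ be a domain with $\int_0^1\beta(\Gamma_0,r)\,dr/r<\infty$, for instance any $C^{1,\mathrm{Dini}}$ domain. For a positive time this condition persists, $\Gamma_t$ is $C^1$, and $u(t)$ is Lipschitz. For every $s>1$, a $C^{1,|\log r|^{-s}}$ boundary remains $C^{1,|\log r|^{1-s}}$ for a positive time.*

### Method

The unbounded part of $\nabla u$ acts at each scale as a trace-free linear map, so it does not change the areas of triangles. This yields a comparison principle for $\beta_x$ along a single trajectory (§3).

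For (b) we reverse time and construct a corner that flattens at a prescribed rate. One of its edges lies along the unstable direction for the angular dynamics. We therefore prescribe that edge on a surface in space-time instead of at time zero, and solve by Schauder's theorem (§4).

Several ingredients have precedents. Comparison with a half-plane comes from [BC]. Lemma 2.3 is a form of the key lemma of [KS, EJe]. The time scale $t|\log r|$ in §5 is that of [EJe, EJo]. Time-dependent exponents go back to [BaC].

## 2. Flatness and strain

In §§2–3, constants $C$ depend only on $M$ and $\alpha$. Primed constants may also depend on the boundary. $B_r$ is the open disc of radius $r$ about $0$.

### 2.1 Geometry

We have
$$
\beta_x\le\tfrac12,\qquad r^2\beta_x(r)\text{ is nondecreasing},\qquad \beta_x(r)\le27\beta_{x'}(3r)\ \text{ if }|x-x'|\le r. \tag{2.1}
$$
For the last inequality, write the signed area of a triangle as a sum of three signed areas with vertex $x'$. Also, if $\Gamma\cap\overline{B_r(x)}$ lies within distance $d$ of a line, then $\beta_x(r)\le3d/r$.

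**Lemma 2.1.** *Suppose $\Gamma$ meets every circle of radius at most $r_0$ about $x\in\Gamma$.*

*(a) If $y,z\in\Gamma-x$ and $0<|z|\le|y|\le r_0$, the lines $\mathbb Ry$ and $\mathbb Rz$ make an angle at most $C\int_{2|z|}^{4|y|}\beta_x(s)\,ds/s$.*

*(b) Let $r\le r'\le r_0$. If $|\operatorname{Im}y|\le\delta r'$ on $(\Gamma-x)\cap\overline{B_{r'}}$, then*
$$|\operatorname{Im}z|\le Cr\Big(\delta+\int_{2r}^{4r'}\beta_x(s)\frac{ds}s\Big)\quad\text{on }(\Gamma-x)\cap\overline{B_r}.$$

*Proof.* If $|z|\le|y|$, then
$$\operatorname{dist}(z,\mathbb Ry)=|y\wedge z|/|y|\le16|y|\beta_x(s)\qquad\text{for } s\in[2|y|,4|y|].$$
This gives (a) when $|y|\le2|z|$. In general, insert points of $\Gamma-x$ of moduli $2^{-j}|y|$ and add the angles. For (b), apply (a) to points $y',y$ of moduli $r',r$, and then use the displayed inequality. ∎

**Lemma 2.2.** *Let $\Gamma$ bound a domain. If $\Gamma$ is $C^{1,\varphi}$, then $\beta(\Gamma,\cdot)\le C'\varphi$. Conversely, let $w$ be a Dini gauge. If $\beta_x\le C'w$ for all $x$ in a relatively open part of $\Gamma$, that part is $C^{1,w_*}$.*

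*Proof.* For small $r$, a $C^{1,\varphi}$ boundary lies in $B_r(x)$ within $C'r\varphi(r)$ of its tangent line. This proves the first claim.

For the converse, Lemma 2.1(a) shows that the line through $x$ and $y\in\Gamma$ converges, as $y\to x$, to a line $T_x$. It also shows that these two lines make an angle at most $C'w_*(|x-y|)$. Hence $T_x$ and $T_y$ make an angle at most $C'w_*(|x-y|)$.

Near $x$ all chords are almost parallel to $T_x$, so the projection onto $T_x$ is injective. Since $\Gamma$ is a topological curve, it is locally a graph over an interval. This graph is differentiable, with tangent lines $T_y$. ∎

### 2.2 The velocity

Let $u$ be divergence-free, with $|u|\le M$ and $0\le\omega=\operatorname{curl}u\le1$. For $k\ge0$ define
$$
a_x(j)=\frac1{2\pi i}\int_0^{2\pi}\omega(x+e^{-j+i\theta})e^{2i\theta}\,d\theta,\qquad A_x(k)=\int_0^ka_x(j)\,dj .
$$
Note that $|a_x|\le1$.

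**Lemma 2.3.** *If $|z|\le e^{-k}$, then*
$$|u(x+z)-u(x)-A_x(k)\bar z|\le Ce^{-k},\qquad |A_{x+z}(k)-A_x(k)|\le C.$$
*In particular, $u$ is log-Lipschitz.*

*Proof.* We may assume $x=0$ and $k\ge2$. Put $r=e^{-k}$. The field $u-K*(\omega1_{B_1})$ is bounded and harmonic in $B_1$. The vorticity in $B_{2r}$ induces a velocity $O(r)$. For $|\zeta|>2r$,
$$K(z-\zeta)-K(-\zeta)=\frac{\bar z}{2\pi i\bar\zeta^2}+O(r^2|\zeta|^{-3}).$$
Integration gives the first bound. For the second, use the first to expand $u(z+r)-u(z)$ about the two base points $0$ and $z$. ∎

Now let $\omega=1_\Omega$, with $\Omega$ open and $\Gamma=\partial\Omega$. For $x\in\Gamma$,
$$|a_x(j)|\le C\beta_x(2e^{-j}). \tag{2.2}$$
Indeed, the points of $\Gamma$ on the circle of radius $e^{-j}$ about $x$ lie in two antipodal arcs of angular length $C\beta_x(2e^{-j})$. The function $\omega$ is constant on each remaining arc, and $e^{2i\theta}$ has integral zero on every half-circle.

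If $x$ has distance $e^{-k}$ from $\Gamma$, then $a_x(j)=0$ for $j>k$. For $j\le k$, Lemma 2.3 compares $A_x(j)$ with its value at a nearest boundary point. Thus Lemma 2.3 and (2.2) give
$$\|\nabla u\|_\infty\le C\Big(1+\int_0^1\beta(\Gamma,r)\frac{dr}r\Big). \tag{2.3}$$

A *pair at $x\in\Gamma$* is $(y,z)\ne(0,0)$ with $x+y,\ x+z\in\Gamma$. Put
$$R=(|y|^2+|z|^2)^{1/2},\qquad n=-\log R,\qquad q=|y\wedge z|/R^2,$$
and call $n$ the *depth* of the pair. Let the three points move with the fluid, and put $\sigma=\dot R/R=-\dot n$. For $n\ge0$, Lemma 2.3 gives
$$\sigma=R^{-2}\operatorname{Re}\big(A_x(n)(\bar y^2+\bar z^2)\big)+O(1),\qquad |\sigma|+|\dot q|\le C(1+n). \tag{2.4}$$

**Lemma 2.4.** *Let $w$ be a gauge and suppose $\beta_x\le w$. Every pair at $x$ with $R\le1$ satisfies*
$$\Big|\frac d{dt}(y\wedge z)\Big|\le CR^2w(R)\Big(1+\log_+\frac1{w(R)}\Big).$$
*If $\beta(\Gamma,\cdot)\le w$, the logarithm can be omitted.*

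*Proof.* Take $x=0$. Since $w(r)\ge r^\alpha$ for $r\le 1$, we may assume $R\le1/4$.

For $r\le1$, let $L_r$ be a line through $0$ and a point of $\Gamma\cap\overline{B_r}$ of largest modulus. Since $sw(s)$ increases, $\Gamma\cap\overline{B_r}$ lies in a strip of width $Crw(r)$ about $L_r$. Outside this strip, $\omega$ agrees in $B_r$ with a function $\omega_r$ that is constant, equal to $0$ or $1$, on each side of $L_r$.

These functions are homogeneous of degree zero. Hence $\|\omega_r-\omega_s\|_{L^1(B_1)}\le Cw(r)$ for $r\le s\le2r$. Summing over dyadic scales gives
$$\|\omega-\omega_r\|_{L^1(B_s)}\le Cs^2\max(s/r,r/s)^\alpha w(r)\qquad(r,s\le1). \tag{2.5}$$

Fix $r=2R$. Let $u_r$ be the piecewise linear shear flow that has curl $\omega_r$ and vanishes on $L_r$. Write
$$u=u_r+u_{\rm near}+F,\qquad u_{\rm near}=K*\big((\omega-\omega_r)1_{B_r}\big).$$
On $\Gamma\cap\overline{B_R}$ we have $|u_r|\le Crw(r)$. Integrating $|K|$ over the strip gives
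$$|u_{\rm near}|\le Crw(r)\big(1+\log_+(1/w(r))\big).$$

The field $F$ is the sum of $K*((\omega-\omega_r)1_{B_1\setminus B_r})$ and a bounded harmonic field in $B_1$. By (2.5) and $\alpha<1$, we have $|\nabla^2F|\le Cw(r)/r$ on $B_R$. The matrix $Q=\nabla F(0)$ is trace-free, so $Qy\wedge z+y\wedge Qz=0$. This proves the first claim.

For the second, it suffices to show $|u_{\rm near}(\zeta)|\le Crw(r)$ for $\zeta\in\Gamma\cap\overline{B_R}$. By (2.5), the region outside $B=B_R(\zeta)$ contributes at most $Crw(r)$. Let $\omega_r^\zeta$ be the analogue of $\omega_r$ with base point $\zeta$. On $B$, split
$$\omega-\omega_r=(\omega-\omega_r^\zeta)+\big(\omega_r^\zeta-\omega_r(\cdot-\zeta)\big)+\big(\omega_r(\cdot-\zeta)-\omega_r\big).$$

* By (2.5) at $\zeta$, the first term contributes at most $C\sum_{s=2^{-j}r}s(r/s)^\alpha w(r)\le Crw(r)$.
* The third term is $0$ or $\pm1$ times the indicator of the strip between $L_r$ and $\zeta+L_r$, of width $d\le Crw(r)$. The velocity it induces at $\zeta$ has zero normal component, by the symmetry of $B$. Its tangential component is at most $\frac1{2\pi}\int_0^d\int_{\mathbb R}\frac{b}{a^2+b^2}\,da\,db=d/2$.
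* The second term has $L^1(B)$ norm at most $Cr^2w(r)$, by the triangle inequality. It is homogeneous of degree zero about $\zeta$, so it contributes at most $Crw(r)$. ∎

## 3. A comparison principle and global regularity

Consider a patch solution on $I=[t_0,t_1]$. Let $\mathcal X$ consist either of one boundary trajectory, in which case set $\iota=1$, or of all boundary trajectories, in which case set $\iota=0$.

**Proposition 3.1.** *There are constants $C_1,\Lambda$, depending only on $M,\alpha$, with the following property. Let $G\in C^1(I\times[0,\infty))$ satisfy $|\partial_nG|\le\alpha$ and $G(t,0)\le0$. Call a pair of depth $n\ge0$ at $X(t)$, $X\in\mathcal X$, **critical** if*
$$q>e^{-G(t,n)}\qquad\text{and}\qquad\beta_{X(t)}(e^{-j})\le e^{1-G(t,j)}\ \text{ for }0\le j\le n .$$
*Assume that every critical pair satisfies, at $(t,n)$,*
$$\partial_tG-(2+\partial_nG)\sigma+C_1(1+\iota G)\le0. \tag{3.1}$$
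*Suppose the bound*
$$\beta_{X(t)}(e^{-n})\le e^{-G(t,n)}\qquad(X\in\mathcal X) \tag{3.2}$$
*holds at $t=t_0$ for $0\le n\le N$. Then it holds on $I$ for $0\le n\le\frac12Ne^{-\Lambda|I|}$. In particular, if it holds initially for all $n\ge 0$, it persists for all $n\ge0$.*

*Proof.* Put $P(t)=Ne^{-\Lambda(t-t_0)}$ and
$$H(t,n)=\min\{G(t,n),\ \alpha(P(t)-n)\}.$$
Then $H$ is $\alpha$-Lipschitz in $n$. If $H=G$ at $(t,n)$, then $H=G$ on $\{t\}\times[0,n]$. Since $G\le\alpha n$, this is the case for $n\le P/2$.

Because $e^{-2n-H}$ decreases in $n$, it suffices to prove that
$$q\le e^{-H(t,n)}\quad\text{for all pairs of depth }n\ge0\text{ at }X(t),\ X\in\mathcal X. \tag{3.3}$$
This holds at $t_0$. Let $[t_0,t']$ be the maximal interval on which it holds, and suppose $t'<t_1$.

Inequality (3.3) is automatic unless $H\ge\log2$, which forces $\log2\le n\le P\le N$. In this range $e^{-H}\ge e^{-N}$, and $q,n,H$ are uniformly Lipschitz along the flow by (2.4). So there is $h>0$ such that $q\le e^{1-H}$ for all pairs up to time $t'+h$. Equivalently, $\beta_{X(t)}(e^{-j})\le e^{1-H(t,j)}$ for all $j\ge0$.

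Follow one pair on $[t',t'+h]$, and consider times at which $f=\log q+H(t,n)$ is positive. Lemma 2.4, with gauge $e^{1-H}$, gives
$$\Big|\frac d{dt}\log|y\wedge z|\Big|\le C_1(1+\iota H).$$
This defines $C_1$. Therefore, at almost every such time,
$$\dot f\le C_1(1+\iota H)-2\sigma+\frac d{dt}H(t,n(t)),$$
and the last derivative is that of a branch attaining the minimum.

If this branch is $G$, the pair is critical, and (3.1) gives $\dot f\le0$. Otherwise, (2.4) and $\log 2\le n\le P$ give $\dot f\le CP-\alpha\Lambda P\le0$ for $\Lambda$ large. Thus $f$ cannot become positive. This contradicts the maximality of $t'$. ∎

We will also use time reversal. If $\omega(t,z)$ is the vorticity of a patch solution, or solves (1.1), the same is true of $\omega(-t,\bar z)$.

**Proof of Theorem 2.** Let $g(n)=-\log w(e^{-n})$ and $\tilde g(n)=\int_n^{n+1}g-1$. Then $\tilde g\in C^1$, $|\tilde g'|\le\alpha$, and $g-2\le\tilde g\le g$.

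Apply Proposition 3.1 to all boundary trajectories, with $G=\tilde g(n)-V(t)$. For a critical pair, (2.2) and (2.4) give $|\sigma|\le CS(V)$. Hence (3.1) holds if $C_0$ is large. The gradient bound follows from (2.3). ∎

**Proof of Corollary 3.** Put
$$w(r)=r^{1/2}+C\int_0^2\min(r/s,s/r)^{1/2}\beta(\Gamma_0,s)\frac{ds}s .$$
This is a Dini gauge of exponent $1/2$. By (2.1), it dominates $\beta(\Gamma_0,\cdot)$ for large $C$. Apply Theorem 2 and Lemma 2.2. For the last assertion, use instead a gauge equal to $C'|\log r|^{-s}$ near $0$. ∎

**Proof of Theorem 1(a).** For small $r_0$ and large $C'$, the function $w(r)=C'\varphi(\min(r,r_0))$ is a Dini gauge dominating $\beta(\Gamma_0,\cdot)$. Let $g(n)=-\log w(e^{-n})$. By regularity, $g(n)-s\log n$ is eventually nondecreasing. So for large $k$,
$$S(g(k))\le1+k+\int_k^\infty(k/n)^s\,dn\le C'k.$$
Therefore
$$\int^\infty\frac{dV}{S(V)}\ge c'\int^\infty\frac{g'(k)}k\,dk=\infty .$$
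The last equality follows by integration by parts from $\int^\infty g(k)k^{-2}dk=\infty$, which is the hypothesis $J(\varphi)=\infty$.

Thus $V$ is finite for all time, whatever the value of $C_0$. Theorem 2, Lemma 2.2 and time reversal finish the proof. ∎

## 4. Construction of the singular solution

From now on $J(\varphi)<\infty$. We construct a solution that has a corner at $t=0$ and is $C^{1,\varphi}$ for small $t>0$.

### 4.1 Parameters

**Lemma 4.1.** *There is a continuous $\mu:[0,\infty)\to[0,\frac14]$, smooth on $(0,\infty)$, such that*
$$|k\mu'(k)|\le\mu(k),\qquad\int_0^\infty\mu(k)\frac{dk}k\le1,\qquad\mu(k)\ge c_\mu k^{-1/8}\quad(k\ge1),$$
*and such that $g(k):=\int_0^k\mu$ satisfies $|\log\varphi(e^{-k})|=o(g(k))$ as $k\to\infty$.*

*Proof.* The function $f(k)=|\log\varphi(e^{-k})|$ is nondecreasing and $\int_1^\infty f/k^2<\infty$. Hence $\sum_{j\ge0}2^{-j}f(2^{j+2})<\infty$. Choose positive $\lambda_j\to\infty$ so that $c_j=\lambda_j2^{-j}f(2^{j+2})+2^{-j/8}$ has finite sum $Z$. Put
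$$\mu(k)=\frac1{2Z}\sum_{j\ge0}c_j\frac{2^jk}{4^j+k^2}.$$
Each fraction is at most $1/2$, satisfies the derivative bound, and has integral $\pi/2$ against $dk/k$. On $[2^j,2^{j+1}]$ we have $\mu\ge c_j/(5Z)$. This gives the lower bound for $\mu$, and also $g\ge\lambda_jf/(5Z)$ on $[2^{j+1},2^{j+2}]$. ∎

Fix a simply connected domain or a layer $D\subset U$ whose boundary is smooth except at $0$, with
$$D\cap B_{1/4}=\{0<\arg z<\pi/2\}\cap B_{1/4}.$$
Let $\mathcal N$ be its closed $1$-neighbourhood. Let $M$ bound $2|K_U*\omega|$ for all $0\le\omega\le1_{\mathcal N}$. We use Proposition 3.1 with $\alpha=1/2$. From now on $C,c$ depend only on $D$.

We choose parameters in the following order, each depending on $D$, $\mu$ and the preceding ones:
$$\eta\text{ small},\quad\varepsilon=\eta/100,\quad k_0\text{ large},\quad T\text{ small},\quad k_1\ge k_0\text{ large},\quad t_1\text{ small}.$$
In particular, $e^{-C_1T}\ge1/2$.

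Near the origin write $z=e^{-k+i\theta}$, and call $k$ the *depth* of $z$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ for $k\le3$ and $\chi=1$ for $k\ge4$. Put
$$\tau(k)=T\chi(k)\int_k^\infty\mu(j)\frac{dj}j,\qquad\vartheta(k)=\varepsilon(2-k^{-1/8}).$$
Then $0\le\tau\le T$ and $|\tau'|+|\tau''|\le CT/k$. For $k\ge4$ we have $-\tau'(k)\ge c_\mu Tk^{-9/8}$. So we can choose $k_1$ such that
$$\tau(j)-\tau(j+j^{3/4})\ge j^{-1/2}\qquad(j\ge k_1).$$
Define
$$\mathcal O=\{(t,k):\ k\ge4,\ \ 0\le t\le\tau(k)-k^{-1/2}1_{k\ge k_1}\}.$$
By the choice of $k_1$,
$$0\le t\le\tau(k),\quad4\le j\le k-k^{3/4}\quad\Longrightarrow\quad(t,j)\in\mathcal O. \tag{4.1}$$

### 4.2 A convex set of vorticities

Let $\mathcal C$ be the set of $\omega\in C([0,T];H^{-1}(U))$ such that

* $0\le\omega\le1_{\mathcal N}$ and $\|\omega(t)-\omega(s)\|_{H^{-1}}\le M|\mathcal N|^{1/2}|t-s|$;
* for each $t$, and almost every $(k,\theta)$ with $(t,k)\in\mathcal O$,
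$$
\omega(t,e^{-k+i\theta})=\begin{cases}1,&\vartheta(k)<\theta<\frac\pi2-\vartheta(k),\\[2pt]0,&\frac\pi2+\vartheta(k)<\theta<2\pi-\vartheta(k).\end{cases} \tag{4.2}
$$

This set is convex and contains $1_D$. It is compact, by the theorems of Rellich and Arzelà–Ascoli.

For $\omega\in\mathcal C$ let
$$v(t,z)=(K_U*\omega(t))(z)-(K_U*\omega(t))(0).$$
This field is continuous, divergence-free and log-Lipschitz in $z$. It satisfies $|v|\le M$, and its flow fixes $0$. Write $a(t,k)$ and $A(t,k)$ for the quantities of §2.2 at $x=0$. By Lemma 2.3, trajectories in $B_{1/4}\setminus\{0\}$ satisfy
$$-\dot k+i\dot\theta=A(t,k)e^{-2i\theta}+O(1)=O(k). \tag{4.3}$$

For small $T$, no particle moves by more than $e^{-5}$, and the flow maps are Hölder continuous with exponent $3/4$. Moreover, every particle other than $0$ that visits $\overline{B_{e^{-3}}}$ has the following properties on $[0,T]$.

* **(F1)** Its depth varies by at most a factor $2$. If its depth is ever at most $k_0$, its argument varies by at most $\varepsilon$.
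* **(F2)** We have $\frac12\le\frac d{dt}\big(t-\tau(k(t))\big)\le\frac32$. Hence $t=\tau(k(t))$ at exactly one time in $[0,T]$, which we call its *crossing time*.

**Lemma 4.2.** *Let $\omega\in\mathcal C$, $k\ge k_0$ and $t\le\tau(k)$. Then*
$$\Big|A(t,k)-\frac k{2\pi}\Big|\le3\varepsilon k. \tag{4.4}$$
*Moreover, with $\theta$ taken modulo $\pi$,*
$$
\dot\theta\le-k^{3/4}\ \text{ on }[\vartheta(k),\tfrac\pi2-\vartheta(k)],\qquad\dot\theta\ge k^{3/4}\ \text{ on }[\tfrac\pi2+\vartheta(k),\pi-\vartheta(k)]. \tag{4.5}
$$

*Proof.* Let $(t,j)\in\mathcal O$, and write $a=a(t,j)$ and $\vartheta=\vartheta(j)$. The exact quadrant has $a=1/2\pi$. So (4.2) gives $|a-1/2\pi|\le2\varepsilon$. With (4.1), this proves (4.4).

Next,
$$\operatorname{Im}(e^{-2i\vartheta}a)=-\frac1{2\pi}\int\big(\omega-1_{(\vartheta,\pi/2+\vartheta)}\big)\cos(2\theta-2\vartheta)\,d\theta\le0.$$
Indeed, both factors in the integrand are nonnegative on $|\theta|<\vartheta$, both are nonpositive on $|\theta-\pi/2|<\vartheta$, and the first vanishes elsewhere. Symmetrically, $\operatorname{Im}(e^{2i\vartheta}a)\ge0$. Thus $|\arg a|\le2\vartheta(j)$.

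For $j\le k$ and $\theta\in[\vartheta(k),\pi/2-\vartheta(k)]$, it follows that $\operatorname{Im}(ae^{-2i\theta})\le-c(\vartheta(k)-\vartheta(j))$. By (4.1) and (4.3),
$$\dot\theta\le-c\int_4^k(\vartheta(k)-\vartheta(j))\,dj+Ck^{3/4}\le-c\varepsilon k^{7/8}+Ck^{3/4}\le-k^{3/4}.$$
Replacing $\theta$ by $\theta+\pi/2$ changes the sign of $Ae^{-2i\theta}$, which gives the other inequality. ∎

### 4.3 The fixed point

Fix a smooth nondecreasing $\Theta$ with $\Theta(\kappa)=\pi/2$ for $\kappa\le2k_1$ and $\Theta(\kappa)=\pi-\eta$ for $\kappa\ge3k_1$. Put $p(\kappa)=e^{-\kappa+i\Theta(\kappa)}$. Given $\omega\in\mathcal C$, define two families of particles.

* $E_1$ consists of the particles lying on $(0,e^{-3}]$ at time $0$.
* $E_2$ consists of the trajectories $Z_\kappa$, $\kappa\ge3$, determined by $Z_\kappa(\tau(\kappa))=p(\kappa)$.

**Lemma 4.3.** *Up to its crossing time, a particle of $E_1$ satisfies $|\theta|\le\vartheta(k)$, and a particle of $E_2$ satisfies $\pi/2-\vartheta(k)\le\theta\le\pi-\eta$. For particles whose depth is ever at most $k_0$, these bounds hold on all of $[0,T]$. Finally, on $E_2$ we have $|\theta-\pi/2|\le\vartheta(k)$ whenever $(t,k)\in\mathcal O$.*

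*Proof.* If the depth is ever at most $k_0$, use (F1), noting that in this case a particle $Z_\kappa$ has $\Theta(\kappa)=\pi/2$.

Otherwise (4.5) applies up to the crossing time, while $|\frac d{dt}\vartheta(k)|\le C$. So the sector $|\theta|\le\vartheta(k)$ is invariant forward in time, and the sector $|\theta-\pi/2|\le\vartheta(k)$ is invariant backward in time. Backward in time, the argument of $Z_\kappa$ decreases until it enters the latter sector. This proves the first assertion.

Suppose $Z_\kappa$ is outside that sector at a time $t\le\tau(\kappa)$, at depth $k$. Then $\kappa>2k_1$, so $k\ge k_1$. Also $\dot\theta\ge(k/2)^{3/4}$ on $[t,\tau(\kappa)]$. By (F2),
$$\tau(k)-t\le\tfrac32(\tau(\kappa)-t)\le Ck^{-3/4}<k^{-1/2}.$$
Thus $(t,k)\notin\mathcal O$. ∎

By uniqueness of the crossing time, $\kappa\mapsto Z_\kappa(0)$ is injective, and $|Z_\kappa(0)|<e^{-3}$ for $\kappa>3$. This map tends to $0$ as $\kappa\to\infty$. It is locally $3/4$-Hölder, so its image has zero area.

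By Lemma 4.3, the image is a crosscut of the upper half of $B_{e^{-3}}$, from $ie^{-3}$ to $0$. Define $\Omega_0$ from $D$ by replacing the quarter-disc $D\cap B_{e^{-3}}$ with the part of the half-disc to the right of this crosscut. Let $\Omega_t$ be its image under the flow of $v$, and set $\mathcal F(\omega)(t)=1_{\Omega_t}$.

*The map $\mathcal F$ sends $\mathcal C$ into itself.* The support condition is clear, and the $H^{-1}$ bound follows from the transport equation.

To check (4.2), let $(t,k)\in\mathcal O$. Then $(s,k)\in\mathcal O$ for all $s\in[0,t]$. All boundary points at depth $k$ belong to $E_1\cup E_2$. By Lemma 4.3, the two arcs in (4.2) avoid $\Gamma_s$ for all $s\le t$. So $1_{\Omega_s}$ is constant on each arc, independently of $s$. At time $0$, the rays $\theta=\pi/4$ and $\theta=-\pi/2$ avoid $\Gamma_0$ in $B_{1/4}\setminus\{0\}$. The first lies inside $\Omega_0$ and the second outside. This proves (4.2).

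*The map $\mathcal F$ is continuous.* On $\{0\le\omega\le1_{\mathcal N}\}$, the $H^{-1}$ and weak-$*$ topologies agree. So if $\omega_i\to\omega$ in $\mathcal C$, then $v_i\to v$ locally uniformly. By the uniform log-Lipschitz bound, the flows converge locally uniformly. Hence the parametrized crosscuts converge uniformly.

Winding numbers show that $1_{\Omega_0^i}\to1_{\Omega_0}$ off a null set. Thus $\mathcal F(\omega_i)(t)\to\mathcal F(\omega)(t)$ weakly for each $t$. Compactness of $\mathcal C$ upgrades this to convergence in $\mathcal C$.

Schauder's theorem now gives a fixed point $\omega=1_{\Omega_t}$, which we keep from now on. The pair $(v,\Omega_t)$ is a patch solution. Translating it by $\int_0^t(K_U*\omega(s))(0)\,ds$ gives a solution of (1.1).

## 5. The corner is a right angle

Put $\psi=\theta$ on $E_1$ and $\psi=\theta-\pi/2$ on $E_2$. Let $\psi_i(s,k)$ be the supremum of $|\psi|$ over the points of $E_i$ at depth $k$ and times $0\le t\le\pi s/k$.

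Fix $L$. Since $\tau(k)\ge c_\mu Tk^{-1/8}$, (4.1) shows that for large $k$, all $(t,j)$ with $0\le t\le\pi L/k$ and $4\le j\le2k$ lie in $\mathcal O$. Hence
$$P_i(s):=\limsup_{k\to\infty}\psi_i(s,k)\le2\varepsilon,\qquad\Psi:=\sup_{s\ge0}\frac{P_1(s)+P_2(s)}{2(1+s)}<\infty .$$
We show that $\Psi=0$.

The difference between $\omega$ and the indicator of the quadrant has opposite signs on the two sides of each edge. Therefore
$$|\operatorname{Im}a(\pi s/k,j)|\le\frac1{2\pi}(\psi_1+\psi_2)(sj/k,j)\qquad(4\le j\le k).$$
Let $F_k(s)=\frac\pi k|\operatorname{Im}A(\pi s/k,k)|$, so that $F_k\le\pi$. Substituting $j=\xi k$ and using the reverse Fatou lemma, we get
$$\limsup_{k\to\infty}F_k(s)\le\int_0^1\Psi(1+s\xi)\,d\xi=\Psi(1+s/2).$$
By dominated convergence, $(F_k-\Psi(1+s/2))_+\to0$ in $L^1(0,L)$.

Follow a particle that has depth $k$ at some time in $[0,\pi L/k]$, using the time variable $s=kt/\pi\in[0,L]$. Its depth stays within $O(L)$ of $k$. By (4.3) and (4.4),
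$$\pm\frac{d|\psi|}{ds}\le-0.9|\psi|+F_k(s)+o(1)\qquad(k\to\infty),$$
uniformly in the particle, with the plus sign on $E_1$ and the minus sign on $E_2$.

On $E_1$, integrate forward from $\psi=0$. On $E_2$, integrate backward from $s=L$, where $|\psi|\le2\varepsilon$. Letting $k\to\infty$ and then $L\to\infty$ gives
$$P_1(s)\le\Psi\int_0^se^{-0.9(s-s')}(1+s'/2)\,ds'\le\Psi s,$$
$$P_2(s)\le\Psi\int_s^\infty e^{-0.9(s'-s)}(1+s'/2)\,ds'\le\Psi(1.8+0.6s).$$
Thus $\Psi\le0.9\Psi$, so $\Psi=0$. In particular, at $t=0$ the two edges are tangent at the origin to the positive real and positive imaginary half-axes.

## 6. Regularity at positive times

For $0<t\le t_1$ define $m=m(t)\ge4$ by $\tau(m)=t$, and set $m(0)=\infty$. Then
$$\dot m=-\frac m{T\mu(m)},\qquad\frac d{dt}g(m)=-\frac mT. \tag{6.1}$$
By taking $t_1$ small we make $m(t_1)$ as large as needed. In particular, $m\ge10k_1$.

We record two consequences of (4.3) and (2.4). Let $\ell\ge k_0$.

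* **(I)** If $|A(t,k)-\ell/2\pi|\le5\varepsilon\ell$, then at time $t$ and depth $k$ the flow points strictly into the sectors $|\theta|\le\eta$ and $|\theta-\pi|\le\eta$. Indeed, $|\dot\theta+\frac\ell{2\pi}\sin2\theta|\le6\varepsilon\ell$.
* **(II)** Suppose a pair at $x$ satisfies $|A_x(n)-\ell/2\pi|\le5\varepsilon\ell$ and $|\operatorname{Im}y|,|\operatorname{Im}z|\le R/10$. Then $\sigma\ge\frac{0.96}{2\pi}\ell-5\varepsilon\ell-C\ge\ell/8$.

### Step 1. Flatness at the origin

Consider the following statement about boundary points of depth $k\ge m(t)$:
$$|\theta|\le\eta\ \text{ on }E_1,\qquad|\theta-\pi|\le\eta\ \text{ on }E_2. \tag{6.2}$$
We first prove it for $m\le k\le(1+2\varepsilon)m$. Such a particle satisfied (6.2) at its crossing time. Along its trajectory $k/m$ increases, because $|\dot k|\le Ck$ and $-\dot m\ge m/T$. So it has stayed in this range of depths since crossing. There $|A-m/2\pi|\le5\varepsilon m$, by (4.4) and $|a|\le1$. Thus (I) gives (6.2).

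Now apply Proposition 3.1 to the trajectory $X\equiv0$, with
$$G(t,n)=\frac T{20}e^{-C_1t}\big(g(n)-g(m(t))\big).$$
For $n\ge m$ we have $G\ge c_{\mu,T}(n^{7/8}-m^{7/8})$. Hence, as $m\to\infty$,
$$\int_m^\infty e^{-G}dn=O_{\mu,T}(m^{1/8}),\qquad\int_{(1+\varepsilon)m-2}^\infty e^{-G}dn\to0. \tag{6.3}$$

A critical pair has $G>0$, so $n>m$. By (2.2), (4.4) and (6.3), it satisfies $|A(t,n)-m/2\pi|\le4\varepsilon m$.

For $e^{-(1+\varepsilon)m}\le r\le e^{-m}$, every $\zeta\in\Gamma_t\cap\overline{B_r}$ satisfies $|\operatorname{Im}\zeta|\le\eta r$. Indeed, either the proved case of (6.2) applies, or $|\zeta|\le e^{-\varepsilon m}r$. If $n\le(1+\varepsilon)m$, use this with $r=R$. Otherwise use Lemma 2.1(b) with $r'=e^{-(1+\varepsilon)m}$, together with (6.3). In both cases
$$|\operatorname{Im}y|,|\operatorname{Im}z|\le C\eta R\le R/10.$$

By (II), $\sigma\ge m/8$. By (6.1), $\partial_tG+C_1G\le m/20$. Since $\partial_nG\ge0$, the left side of (3.1) is at most $m/20-m/4+C_1\le0$.

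Given $N$, choose $t_0>0$ with $m(t_0)\ge N$. Then $G(t_0,n)\le0$ for $n\le N$, so the initial hypothesis is automatic. Letting $N\to\infty$, we obtain
$$\beta_0(e^{-n})\le e^{-G(t,n)}\qquad(0<t\le t_1,\ n\ge0). \tag{6.4}$$

By (2.2), (4.4) and (6.3), it follows that
$$\Big|A(t,k)-\frac\ell{2\pi}\Big|\le4\varepsilon\ell,\qquad\ell=\min(k,m(t)),\quad k\ge k_0,\quad 0\le t\le t_1. \tag{6.5}$$
By (I), statement (6.2) now holds at all depths $k\ge m(t)$.

### Step 2. Continuity of the velocity in time

Let $\kappa\ge3$, $\rho=e^{-\kappa}$ and $0<\delta\le1$. We claim that
$$|v(t,z)-v(t',z')|\le C\rho\kappa\delta^{1/2} \tag{6.6}$$
whenever $|z|,|z'|\le2\rho$, $|z-z'|\le\delta\rho$ and $|t-t'|\le\delta/\kappa$.

The spatial part follows from the log-Lipschitz bound. For the time part, write
$$v(t,z)=\int\Phi(\zeta)\omega(t,\zeta)\,d\zeta,\qquad\Phi(\zeta)=K_U(z-\zeta)-K_U(-\zeta).$$
Cut off $K_U$ smoothly inside $B_{\delta\rho}$, and call the resulting kernel $\Phi_\delta$. This changes the integral by $O(\delta\rho)$. By the transport equation, the new integral has time derivative $\int(v\cdot\nabla\Phi_\delta)\,\omega$.

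On $B_{4\rho}$ we have $|v|\le C\rho\kappa$ and $\int_{B_{4\rho}}|\nabla\Phi_\delta|\le C\log(e/\delta)$. On $\mathcal N\setminus B_{4\rho}$ we have $|v|\le C\kappa|\zeta|$ and $|\nabla\Phi_\delta|\le C\rho|\zeta|^{-3}$, where $|\zeta|$ is the distance to $0$ in $U$. So the time derivative is at most $C\rho\kappa(\log(e/\delta)+\kappa)$. This proves (6.6).

### Step 3. Flatness at birth

Say that $Z_\kappa$ is *born* at time $\tau(\kappa)$, and that every other boundary particle except the origin is born at time $0$. We claim that at birth
$$\beta_X(r)\le(r/|X|)^{1/4}\quad(r>0),\qquad\text{if }X\in E_1\text{ or }X=Z_\kappa\text{ with }\kappa\ge3k_1+1. \tag{6.7}$$
Since $\beta\le1/2$, only $r\le|X|/16$ matters. For $X\in E_1$ the boundary is straight in that ball.

Let $X=Z_\kappa$, $s=\tau(\kappa)$ and $\rho=e^{-\kappa}$. Let $Y$ be a boundary particle with $|Y(s)-p(\kappa)|\le r\le\rho/16$. By (F2), its crossing time $s'$ satisfies $|s'-s|\le CTr/(\rho\kappa)$. Between $s$ and $s'$ it moves by at most $CTr\le r$. So Lemma 4.3 excludes $Y\in E_1$. Hence $Y=Z_{\kappa'}$, where $\kappa'\ge3k_1$ and $\rho'=e^{-\kappa'}$ satisfies $|\rho'-\rho|\le2r$. We have
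$$Y(s)-p(\kappa)=(\rho'-\rho)e^{i(\pi-\eta)}-\int_s^{s'}v(t,Y(t))\,dt,$$
$$s'-s=-\tau'(\kappa)\frac{\rho'-\rho}\rho+O\Big(\frac{Tr^2}{\kappa\rho^2}\Big).$$
Using (6.6) with $\delta=2r/\rho$, we get
$$Y(s)-p(\kappa)=(\rho'-\rho)\Big[e^{i(\pi-\eta)}+\frac{\tau'(\kappa)}\rho v(s,p(\kappa))\Big]+O\big(Tr(r/\rho)^{1/2}\big).$$
The bracket does not depend on $Y$. So $\beta_X(r)\le CT(r/\rho)^{1/2}$, which proves (6.7).

### Step 4. Particles away from the origin

Let $\mathcal Y$ be a compact set of boundary particles not containing the origin. We claim that
$$\beta_{X(t)}(r)\le C_{\mathcal Y}\,r^{1/4}\qquad(X\in\mathcal Y,\ 0\le t\le T). \tag{6.8}$$

Extend the notation $Z_\kappa$ to $\kappa>5/2$. By (6.6), locally uniformly in $\kappa$,
$$Z_{\kappa'}(\tau(\kappa))-p(\kappa)=(\kappa'-\kappa)\big[p'(\kappa)-\tau'(\kappa)v(\tau(\kappa),p(\kappa))\big]+O(|\kappa'-\kappa|^{3/2}).$$
The bracket has modulus at least $(1-CT)e^{-\kappa}>0$. By compactness and injectivity of the flow, boundary particles outside a small label interval about $\kappa$ stay a definite distance from $Z_\kappa$. Near particles outside the closure of $E_2$, the curve $\Gamma_0$ is smooth. Hence $\beta_X(r)\le e^Vr^{1/2}$ at birth, with one constant $V\ge0$ for all $X\in\mathcal Y$.

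Let $s$ be the birth time of $X$. Apply Proposition 3.1 to $X$ on $[s,T]$, with
$$G(t,n)=\tfrac12n-C_2(t-s)(1+n)-V.$$
By (2.4), condition (3.1) holds for a constant $C_2$ depending only on $M$. We may assume $C_2T\le1/4$. This gives (6.8) for $t\ge s$. Time reversal gives it for $t\le s$.

### Step 5. Particles near the origin

Let $X\in E_1\cup E_2$ be born at depth at least $2m(t_1)$, at time $s$. Then $s<t_1$. Let $k(t)$ be its depth, and put $\ell=\min(k(t),m(t))\ge m(t_1)$. We claim that
$$\beta_{X(t)}(r)\le(r/|X(t)|)^{1/8}\qquad(s\le t\le t_1,\ r\le|X(t)|). \tag{6.9}$$

First we show that for these times,
$$|\operatorname{Im}\zeta|\le C\eta|X|\qquad\text{for all }\zeta\in\Gamma_t\text{ with }|\zeta-X|\le|X|/3. \tag{6.10}$$
For $X\in E_1$ this follows from Lemma 4.3 and (6.2), which also show that $E_2$ misses this ball.

For $X\in E_2$, all points of the ball have depth at least $m-1$. The only boundary points not covered by Lemma 4.3 and (6.2) are particles of $E_2$ not yet born. By (F2), these will be born within time $CT/m$, at angle $\pi-\eta$. Meanwhile their argument changes by at most $CT\le\eta$. This proves (6.10).

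Apply Proposition 3.1 to $X$, with
$$G(t,n)=\tfrac14e^{-C_1t}(n-k(t)).$$
The initial bound follows from (6.7). A critical pair satisfies $(R/|X|)^{1/4}<q\le1/2$, so $R<|X|/16$. By (6.10), also $q\le C\eta|X|/R$. Hence
$$R\le C\eta^{4/5}|X|\le r':=\eta^{1/2}|X|.$$
Criticality gives $\beta_X(r)\le e\,(r/|X|)^{1/8}$ for $R\le r\le|X|$. Lemma 2.1(b) and (6.10) therefore yield
$$|\operatorname{Im}y|,|\operatorname{Im}z|\le C(\eta^{1/2}+\eta^{1/16})R\le R/10.$$
The same bound on $\beta_X$, with (2.2) and Lemma 2.3, gives
$$A_X(n)=A_X(k)+O(1)=A(t,k)+O(1).$$

By (6.5) and (II), $\sigma\ge\ell/8$. By (4.3) and (6.5), $|\dot k|\le\ell/4$. So the left side of (3.1) is at most $\ell/16-\ell/4+C_1\le0$. This proves (6.9).

### Step 6. Proof of Theorem 1(b)

Fix $t\in(0,t_1]$. Primed constants may now depend on $t$ and on all parameters. By (6.4),
$$\beta_0(e^{-n})\le C'e^{-\gamma g(n)},\qquad\gamma=T/40.$$

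Let $X$ be a particle covered by (6.9) at time $t$, at depth $k$. For $n\le k$, (2.1) gives $\beta_X(e^{-n})\le C'e^{-\gamma g(n)}$. For $n\ge k$, combine (2.1) with (6.9):
$$
\beta_X(e^{-n})\le\big(C'e^{2(n-k)-\gamma g(k)}\big)^{1/25}\big(e^{-(n-k)/8}\big)^{24/25}\le C'e^{-(n-k+\gamma g(k))/25}\le C'e^{-\gamma g(n)/25}.
$$
The last step uses $g'\le1/4$.

The remaining particles, other than the origin, lie in a compact set to which (6.8) applies. Therefore
$$\beta(\Gamma_t,\cdot)\le C'w,\qquad w(e^{-n}):=e^{-\gamma g(n)/25}.$$
By Lemma 4.1, $w$ is a Dini gauge and
$$w_*(e^{-n})\le e^{-\gamma g(n)/50}\int_0^\infty e^{-\gamma g(j)/50}\,dj\le C'\varphi(e^{-n}).$$
By Lemma 2.2 and (2.3), $\Gamma_t$ is $C^{1,\varphi}$ and $v(t)$ is Lipschitz.

By Lemma 2.3 and (4.4), $\|\nabla v(t)\|_\infty\ge m(t)/8$, which tends to infinity as $t\downarrow0$. At $t=0$, the boundary is $C^1$ away from the origin, by (6.8) and Lemma 2.2. At the origin it has a right-angle corner, by §5.

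Finally, translate as at the end of §4 to obtain a solution $\omega$ of (1.1). Then $\omega(t_1-t,\bar z)$ has all the properties in Theorem 1(b), with $T_*=t_1$. ∎

## References

* **[AHK]** D. M. Ambrose, F. Hadadifard, J. P. Kelliher, *Contour dynamics and global regularity for periodic vortex patches and layers*, arXiv preprint, September 2022.
* **[BaC]** H. Bahouri, J.-Y. Chemin, *Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides*, Arch. Rational Mech. Anal. 127 (1994).
* **[BC]** A. L. Bertozzi, P. Constantin, *Global regularity for vortex patches*, Comm. Math. Phys. 152 (1993).
* **[CS]** J. A. Carrillo, J. Soler, *On the evolution of an angle in a vortex patch*, J. Nonlinear Sci. 10 (2000).
* **[Ch]** J.-Y. Chemin, *Persistance de structures géométriques dans les fluides incompressibles bidimensionnels*, Ann. Sci. École Norm. Sup. 26 (1993).
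* **[CD]** A. Cohen, R. Danchin, *Multiscale approximation of vortex patches*, SIAM J. Appl. Math. 60 (2000).
* **[Da]** R. Danchin, *Évolution temporelle d'une poche de tourbillon singulière*, Comm. Partial Differential Equations 22 (1997).
* **[EJe]** T. M. Elgindi, I.-J. Jeong, *On singular vortex patches, I: Well-posedness issues*, Mem. Amer. Math. Soc. (2023); arXiv:1903.00833.
* **[EJo]** T. M. Elgindi, M. J. Jo, *Cusp formation in vortex patches*, arXiv:2504.02705.
* **[HTZ]** D. Huang, J. Tong, X. Zheng, *Uniformly rotating vortex patches with 90-degree corners*, arXiv:2608.13134.
* **[J]** P. W. Jones, *Rectifiable sets and the traveling salesman problem*, Invent. Math. 102 (1990).
* **[KL]** A. Kiselev, X. Luo, *Illposedness of $C^2$ vortex patches*, Arch. Ration. Mech. Anal. 247 (2023).
* **[KS]** A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).
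* **[L]** S. Lee, *Sharp local well-posedness of $C^1$ vortex patches*, arXiv:2509.26046.
* **[S1]** P. Serfati, *Une preuve directe d'existence globale des vortex patches 2D*, C. R. Acad. Sci. Paris 318 (1994).
* **[S2]** P. Serfati, *Solutions $C^\infty$ en temps, $n$-log Lipschitz bornées en espace et équation d'Euler*, C. R. Acad. Sci. Paris 320 (1995).
* **[Y]** V. I. Yudovich, *Non-stationary flows of an ideal incompressible fluid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
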